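\documentclass[journal,12pt,draftclsnofoot,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\DeclareMathOperator{\spn}{span}

\title{Joint Diagonalization Meets Matching Polynomials: Sharp Thresholds for More Sources than Sensors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
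\maketitle

\begin{abstract}
In underdetermined blind source separation (BSS), autocovariance and cumulant matrices reveal the linear span of the rank-one matrices formed from the columns of the mixing matrix. The standard algebraic methods lift this span to a higher order, where the columns can be found by ordinary joint diagonalization. The question of how many sources the lifting can handle goes back to 2006. A dimension count suggests a limit, but the proved guarantees miss it by a constant factor. We determine the limit asymptotically, at every level of lifting. First, we show that the basic lifting succeeds for generic mixtures on $M$ sensors with up to $(1-o(1))M^2/\sqrt6$ real or $(1-o(1))M^2/\sqrt2$ complex sources, and that these constants are optimal. For rank-one matrices planted in a subspace of $m\times n$ matrices, the threshold is $mn/\sqrt2$. This confirms the prediction of Dastidar, Weicht and Wein, who proved success up to $mn/2$. Second, we show that the threshold at each higher level is given by the smallest zero of a matching polynomial. It follows that, for every fixed $\varepsilon>0$, generic real mixtures of $(1-\varepsilon)M^2/2$ sources are identified in polynomial time, as are generic $n\times n\times n\times n$ tensors of rank $(1-\varepsilon)n^2$. The same argument proves Fr\"oberg's conjecture to leading order for quadratically many quadrics.
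\end{abstract}

\section{INTRODUCTION}
\label{sec:intro}
Many blind source separation (BSS) methods compute a set of matrices that are all diagonal in the coordinates of the sources, and then diagonalize them jointly. JADE uses fourth-order cumulant matrices~\cite{JADE}, and SOBI uses autocovariance matrices~\cite{SOBI}. Miettinen, Nitzan, Vorobyov and Ollila~\cite{MNVO} carried the approach to signals on graphs. Their key observation is that autocovariance matrices for any number of adjacency matrices can be pooled with the cumulant matrices in a single joint diagonalization. Graph dependence then separates the sources that non-Gaussianity does not, and conversely. Their model has equally many sources and sensors.

With $P$ sources and $M<P$ sensors, the pooled matrices have no common diagonalizer. They do still span the space generated by the rank-one matrices $\ba_p\ba_p^\top$, where $\ba_p$ are the mixing vectors. Following an idea of Cardoso~\cite{Cardoso91}, the methods FOOBI~\cite{FOOBI} and SOBIUM~\cite{SOBIUM} use $2\times2$ minors to lift this space to a square joint diagonalization problem. The same lifting decomposes tensors~\cite{DL06} and finds rank-one matrices in a subspace of $m\times n$ matrices~\cite{JLV}. Counting equations shows that it can work only if
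\begin{equation}\label{count}
\binom P2\le\frac{M^2(M^2-1)}{12}\qquad\text{or}\qquad\binom P2\le\binom m2\binom n2
\end{equation}
in the symmetric and the rectangular case, respectively.

Whether this count gives the true limit for generic data has remained open. Sufficiency of the first bound was conjectured in~\cite{StBDL}. Sufficiency of the second was stated in~\cite{DL06}, but Johnston, Lovitz and Vijayaraghavan~\cite{JLV} pointed out a gap in the argument. They proved success for $P\le(1-o(1))mn/4$, with a similar result in the symmetric case. Dastidar, Weicht and Wein~\cite{DWW} improved the rectangular guarantee to $(1-o(1))mn/2$, which is the best that we know of. They also proved failure above $(1+o(1))mn/\sqrt2$, and their experiments indicate that this is the true threshold.

Higher levels of lifting have been proposed in~\cite{DDL17,JLV,TV}. A fixed level is known to certify that a generic subspace of dimension $(1-\varepsilon)mn$ contains no rank-one matrix~\cite{DJL}. The level needed to recover planted matrices is the subject of conjectures in~\cite{TV,GKT}, which are relatives of Fr\"oberg's conjecture on generic forms~\cite{Froberg}.

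\subsection{Contributions}
Our results are as follows.\\
(i) The thresholds of the basic lifting are shown to be $(1+o(1))M^2/\sqrt6$ and $(1+o(1))mn/\sqrt2$. This closes the gap left in~\cite{DWW} and shows that both bounds in \eqref{count} are asymptotically sharp.\\
(ii) The asymptotic threshold is determined at every fixed level. It is expressed through the largest zero of a Hermite polynomial in the symmetric case, and of a Laguerre polynomial in the rectangular case.\\
(iii) The pooled matrices of~\cite{MNVO}, under a rank condition, are shown to identify generic mixtures of $(1-\varepsilon)M^2/2$ graph signals in polynomial time. Corresponding results hold for tensor decomposition.\\
(iv) For a number of generic quadrics proportional to $M^2$, the Hilbert function is found to leading order in every fixed degree. Apart from a discrete set of ratios, the first degree in which it vanishes is found exactly.

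The liftings themselves are not new; our contribution is their analysis. We do not prove that \eqref{count} is sufficient at each finite size.

\subsection{Notation}
Vectors are bold lowercase letters, matrices and tensors are bold capitals, and linear spaces are calligraphic. The field $\F$ is $\mathbb R$ or $\mathbb C$. The complete and complete bipartite graphs are $K_d$ and $K_{d,d'}$. Each index position of a tensor is called a leg. A \emph{slice along} two legs is a matrix obtained by fixing the indices of all other legs.

A property is \emph{generic} if it holds outside the zero set of a nonzero polynomial in the parameters. Finitely many generic properties hold together generically. Our subspaces are spanned by vectors that depend polynomially on parameters. Wherever these vectors are linearly independent, each dimension that we study is the nullity of a matrix with polynomial entries. Its generic value is therefore its minimum, so one example gives an upper bound for it. We refer to this fact as \emph{semicontinuity}.

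\subsection{Organization}
Section~\ref{sec:model} describes the model and the lifted joint diagonalization. The thresholds are derived in Section~\ref{sec:threshold} and applied in Section~\ref{sec:appl}. Section~\ref{sec:num} evaluates them numerically, and Section~\ref{sec:disc} lists what remains open. The proofs are in the appendices and use only elementary algebra and analysis.

\section{Underdetermined Graph Signal BSS}
\label{sec:model}

\subsection{Underdetermined BSS Problem}
Let $\mathbf X=\mathbf\Omega\mathbf Z$, where $\mathbf\Omega=(\ba_1,\dots,\ba_P)\in\mathbb R^{M\times P}$. The rows $\mathbf z_p^\top$ of $\mathbf Z$ are independent zero-mean signals on $N$ nodes with finite fourth moments. The task is to find the columns of $\mathbf\Omega$ up to order and scale. Let $\mathfrak W$ be a set of symmetric $N\times N$ matrices, such as powers of adjacency matrices. The graph autocovariance matrices and the node-averaged fourth-order cumulant matrices are
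\begin{equation}\label{pool}
\frac1N\mathbb E\{\mathbf X\mathbf W\mathbf X^\top\}=\sum_{p=1}^P\lambda_p(\mathbf W)\,\ba_p\ba_p^\top,\qquad
\bC^{i,j}=\sum_{p=1}^P\kappa_p\,a_{i,p}a_{j,p}\,\ba_p\ba_p^\top .
\end{equation}
Here $\mathbf W\in\mathfrak W$, $\lambda_p(\mathbf W)=N^{-1}\mathbb E\{\mathbf z_p^\top\mathbf W\mathbf z_p\}$, and $\kappa_p$ is the average fourth cumulant of the entries of $\mathbf z_p$.

Suppose that the matrices $\ba_p\ba_p^\top$ are linearly independent. Then the vectors $(a_{i,p}a_{j,p})_{p}$ span $\mathbb R^P$, so the cumulant matrices span the same space as the $\ba_p\ba_p^\top$ with $\kappa_p\ne0$. Hence the pooled matrices \eqref{pool} span $\cU=\spn\{\ba_p\ba_p^\top:p\le P\}$ if and only if
\begin{equation}\label{rankcond}
\text{the vectors }(\lambda_p(\mathbf W))_{\mathbf W\in\mathfrak W}\text{ with }\kappa_p=0\text{ are linearly independent.}
\end{equation}
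As in~\cite{MNVO}, graph dependence is needed only for the sources that the cumulants miss. What remains is to find the rank-one matrices in $\cU$. We treat two cases together.
\begin{itemize}
\item[(S)] $\cE$ is the space of symmetric $M\times M$ matrices, and the rank-one elements considered are $\ba\ba^\top$. The \emph{size} is $M$.
\item[(R)] $\cE=\F^{m\times n}$, and the rank-one elements are $\ba\bb^\top$. The \emph{size} is $\min\{m,n\}$.
\end{itemize}
Let $D=\dim\cE$ and $0\le s\le P\le D$. An \emph{$(s,P)$-generic} subspace $\cU$ is spanned by generic rank-one matrices $\bV_1,\dots,\bV_s$ and generic elements $\bV_{s+1},\dots,\bV_P$ of $\cE$. BSS corresponds to $s=P$. Complex mixtures, with matrices $\ba_p\bar\ba_p^\top$, fall under (R) with $m=n=M$, because a nonzero polynomial in $(\ba,\bb)$ cannot vanish identically on $\bb=\bar\ba$.

\subsection{Lifted Joint Diagonalization}
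\label{sec:lift}
We describe a lifting by a graph $H$ whose vertices are the legs of a tensor. In case (S), $H=K_d$ and $\cT_H=\mathrm{Sym}^d(\F^M)$. In case (R), $H=K_{d,d'}$ and $\cT_H=\mathrm{Sym}^d(\F^m)\otimes\mathrm{Sym}^{d'}(\F^n)$. Define
\begin{equation}
\cU^H=\{\bT\in\cT_H:\text{ all slices of $\bT$ along edges of $H$ lie in }\cU\}.
\end{equation}
By the symmetry of $\bT$, it is enough to check one edge.

\emph{Level $k\ge2$} uses $H_k=K_{2k}$ in case (S) and $H_k=K_{k,k}$ in case (R). After the legs are grouped along a perfect matching, $\cT_{H_k}$ is a space of symmetric tensors in $\cE^{\otimes k}$, and $\cU^{H_k}=\cU^{\otimes k}\cap\cT_{H_k}$. This space contains $\bV^{\otimes k}$ for every rank-one $\bV\in\cU$. We say that level $k$ \emph{succeeds} if
\begin{equation}\label{success}
\cU^{H_k}=\spn\{\bV_1^{\otimes k},\dots,\bV_s^{\otimes k}\}.
\end{equation}
For $k=2$, this is the condition required by SOBIUM, by the first version of FOOBI, and by the algorithm studied in~\cite{JLV,DWW}.

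Given a basis of $\cU$, the space $\cU^{H_k}$ is computed from a linear system in $D^{O(k)}$ operations. Suppose that \eqref{success} holds. Draw two random elements of $\cU^{H_k}$ and contract $k-2$ of their $k$ factors with a random linear functional on $\cE$. This gives matrices
\[
\mathbf G=\mathbf B\mathbf\Lambda\mathbf B^\top,\qquad \mathbf G'=\mathbf B\mathbf\Lambda'\mathbf B^\top,\qquad
\mathbf B=(\mathrm{vec}\,\bV_1,\dots,\mathrm{vec}\,\bV_s),
\]
where $\mathbf B$ has full column rank. Almost surely, the diagonal matrices $\mathbf\Lambda,\mathbf\Lambda'$ are invertible and $\mathbf\Lambda\mathbf\Lambda'^{-1}$ has distinct entries. With $+$ denoting the pseudoinverse, the eigenvectors of $\mathbf G\mathbf G'^{+}=\mathbf B\mathbf\Lambda\mathbf\Lambda'^{-1}\mathbf B^+$ for its nonzero eigenvalues are then the columns of $\mathbf B$. This last step is the usual randomized joint diagonalization; see~\cite{HK} and its references.

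\section{Threshold for Lifted Joint Diagonalization}
\label{sec:threshold}
Let $H$ be a finite simple graph and $S$ a set of its vertices. Let $m_j(S)$ count the matchings with $j$ edges inside $S$, and put
\begin{equation}
\mu_S(q)=\sum_{j\ge0}(-1)^jm_j(S)\,q^j .
\end{equation}
We write $\mu_H$ when $S$ is the whole vertex set. This is the matching polynomial~\cite{HL} after a change of variable. Sorting matchings by the edge that covers a vertex $v\in S$ gives
\begin{equation}\label{rec}
\mu_S=\mu_{S\setminus\{v\}}-q\sum_{w\in S,\ w\sim v}\mu_{S\setminus\{v,w\}} .
\end{equation}

If $H$ has an edge, let $q_H\le1$ be the least positive number at which some $\mu_S$ vanishes. On $[0,q_H]$ all $\mu_S$ are nonnegative, so \eqref{rec} shows that they decrease as $S$ grows. Hence $q_H$ is the smallest positive zero of $\mu_H$. For $q<q_H$ we also get $0<\mu_H\le(1-q\deg v)\mu_{H\setminus\{v\}}$, so $q_H\le1/\deg v$ for every non-isolated vertex $v$.

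Define the continuous function $\mu_H^+(q)$ to be $\mu_H(q)$ for $q\le q_H$ and $0$ for $q\ge q_H$. For a graph without edges, put $\mu_H^+=1$.

\subsection{Derivation of the Threshold}
We begin with a model in which each edge has its own subspace. Attach to each vertex $i$ a space $\cV_i$ of dimension $n_i$, and to each edge $e=ij$ a subspace $\cU_e\subseteq\cV_i\otimes\cV_j$. Let $\cN_S$ be the space of tensors in $\bigotimes_{i\in S}\cV_i$ whose slices along every edge $e$ inside $S$ lie in $\cU_e$.

\begin{proposition}\label{prop:multi}
Let $H$ be a graph with at least one edge, and let $0<q_0<q<1$. Let each $\cU_{ij}$ be spanned by $\lfloor(1-q)n_in_j\rfloor$ generic rank-one tensors. Then, as $\min_in_i\to\infty$,
\[
\dim\cN_H\le\big(\mu_H^+(q_0)+o(1)\big)\prod_in_i .
\]
If $q_0\ge q_H$, then $\cN_H=0$ once $\min_in_i$ is large enough.
\end{proposition}
\begin{proof}
See Appendix~\ref{app:multi}.
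\end{proof}
\noindent
The number $q_H$ is Shearer's bound~\cite{Shearer} for the line graph of $H$. Its role in intersections of subspaces was found in~\cite{SMLM}, and He, Li, Sun and Zhang~\cite{HLSZ} proved that it is tight for unrestricted subspaces. We need subspaces spanned by rank-one tensors, so we give a direct proof. The device of splitting the space at one vertex among its edges comes from~\cite{HLSZ} and from the density Tur\'an problem~\cite{CN}.

The next theorem passes to a single subspace and to symmetric tensors.
\begin{Theorem}\label{th:dim}
In case (S) or (R), fix $H$ as in Section~\ref{sec:lift} and fix $q\in(0,1)$. Let the size tend to infinity with $P/D\to1-q$, and let $s\le P$ be arbitrary. For an $(s,P)$-generic subspace,
\begin{equation}\label{limit}
\frac{\dim\cU^H}{\dim\cT_H}\longrightarrow\mu_H^+(q).
\end{equation}
The lower bound in \eqref{limit} holds for all $P$-dimensional subspaces.
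\end{Theorem}
\begin{proof}
See Appendix~\ref{app:dim}.
\end{proof}
\noindent
For $q>q_{H_k}$, Theorem~\ref{th:dim} says only that $\dim\cU^{H_k}=o(D^k)$, whereas \eqref{success} requires the dimension to be exactly $s$. The gap is closed by exchanging sources. One unwanted element of $\cU^{H_k}$ would produce a positive multiple of $D^k$ independent elements after a small fraction of new sources is added. Counting arguments of this kind occur in the theory of weak saturation~\cite{Kalai}. We obtain our main result.

\begin{Theorem}\label{th:main}
In case (S) or (R), fix $k\ge2$ and $\varepsilon>0$. For all sufficiently large sizes and all $0\le s\le P\le D$:
\begin{itemize}
\item[(a)] if $P\le(1-q_{H_k}-\varepsilon)D$, then level $k$ succeeds for an $(s,P)$-generic subspace;
\item[(b)] if $P\ge(1-q_{H_k}+\varepsilon)D$, then level $k$ fails for every $P$-dimensional subspace.
\end{itemize}
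\end{Theorem}
\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}
\noindent
Counting matchings gives
\begin{equation}\label{classical}
\mu_{K_d}(q)=q^{d/2}\mathrm{He}_d(q^{-1/2}),\qquad \mu_{K_{k,k}}(q)=(-q)^kk!\,L_k(1/q),
\end{equation}
where $\mathrm{He}_d$ is the probabilists' Hermite polynomial and $L_k$ is the Laguerre polynomial. Thus $1/q_{H_k}$ is the square of the largest zero of $\mathrm{He}_{2k}$ in case (S), and the largest zero of $L_k$ in case (R). The classical asymptotics of these zeros~\cite{Szego} give $q_{H_k}\sim1/(8k)$ and $q_{H_k}\sim1/(4k)$, respectively.

\subsection{Threshold for FOOBI and SOBIUM}
At level two, the polynomials are $\mu_{K_4}=1-6q+3q^2$ and $\mu_{K_{2,2}}=1-4q+2q^2$. Their smallest zeros are $1-\sqrt{2/3}$ and $1-1/\sqrt2$, so Theorem~\ref{th:main} specializes as follows.
\begin{corollary}\label{cor:two}
Let $P^*=M^2/\sqrt6$ in case (S) and $P^*=mn/\sqrt2$ in case (R). For every $\varepsilon>0$, all sufficiently large sizes and every $s\le P$, level two succeeds generically if $P\le(1-\varepsilon)P^*$ and fails if $P\ge(1+\varepsilon)P^*$.
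\end{corollary}
\noindent
The failure statement at this level already follows from counting equations. The success statement is the new part. In case (R) it holds for any relation between $m$ and $n$, provided that both grow.

\section{Nearly Maximal Numbers of Components}
\label{sec:appl}

\subsection{Mixing Matrices and Tensors}
At most $D$ matrices $\bV_p$ can be linearly independent. Since $q_{H_k}\le1/k$, a fixed level comes within any prescribed fraction of this limit.
\begin{corollary}\label{cor:alg}
Fix $\varepsilon\in(0,1)$. For large sizes, each of the following is recovered, up to order and scale, with $D^{O(1/\varepsilon)}$ arithmetic operations and one eigendecomposition:
\begin{itemize}
\item[(a)] a generic real mixing matrix with $P\le(1-\varepsilon)M^2/2$ columns, from the matrices \eqref{pool}, provided that \eqref{rankcond} holds;
\item[(b)] the $P$ generic rank-one terms of an $m\times n\times\ell$ tensor, if $P\le\min\{\ell,(1-\varepsilon)mn\}$;
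\item[(c)] the $P$ generic rank-one terms of an $n\times n\times n\times n$ tensor, if $P\le(1-\varepsilon)n^2$, and those of a symmetric $M\times M\times M\times M$ tensor, if $P\le(1-\varepsilon)M^2/2$.
\end{itemize}
The count excludes a cost linear in the number of input matrices or slices.
\end{corollary}
\begin{proof}
See Appendix~\ref{app:cor}.
\end{proof}
\noindent
For $n\times n\times n\times n$ tensors, this doubles the rank $(1-o(1))n^2/2$ reached in~\cite{DWW}.

\subsection{Generic Quadrics}
Let $h_d$ be the dimension of the degree-$d$ part of $\F[x_1,\dots,x_M]/(f_1,\dots,f_r)$, where the $f_i$ are generic quadratic forms. Fr\"oberg's conjecture~\cite{Froberg} states that $\sum_dh_dt^d$ is the series $(1-t^2)^r/(1-t)^M$, cut off at its first nonpositive coefficient. It was proved in degree three in~\cite{HoLa}, and it is commonly assumed in estimates of the cost of solving polynomial systems~\cite{BFS}. When $r\sim qM^2/2$, the coefficient of $t^d$ in this series is $(\mu_{K_d}(q)+o(1))M^d/d!$.
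\begin{corollary}\label{cor:froberg}
Fix $d\ge2$ and $q\in(0,1)$, and let $M\to\infty$ with $r\sim qM^2/2$. If $q<q_{K_d}$, then $h_d=(\mu_{K_d}(q)+o(1))M^d/d!$. If $q>q_{K_d}$, then $h_d=0$ for all large $M$.
\end{corollary}
\begin{proof}
See Appendix~\ref{app:cor}.
\end{proof}
\noindent
In particular, if $d\ge3$ and $q_{K_d}<q<q_{K_{d-1}}$, then the ideal first contains all forms in degree exactly $d$, as the conjecture predicts.

\section{Numerical Values}
\label{sec:num}
Table~\ref{tab} lists the thresholds obtained from \eqref{classical}. They are values of the proved formulas, not simulation results. Level three already handles about $91\%$ of the ambient dimension in the symmetric case.

\begin{table}[h]
\centering
\begin{tabular}{lcccc}
\hline
Level $k$ & 2 & 3 & 4 & 5\\ \hline
Symmetric case (S) & 0.816 & 0.910 & 0.942 & 0.958\\
Rectangular case (R) & 0.707 & 0.841 & 0.894 & 0.921\\ \hline
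\end{tabular}
\caption{Limiting value $1-q_{H_k}$ of the largest ratio $P/D$ at which level $k$ succeeds.}
\label{tab}
\end{table}

For $M=4,\dots,8$, the first bound in \eqref{count} allows $6,10,15,20,26$ sources. The corresponding values of $M^2/\sqrt6$ are $6.5,\,10.2,\,14.7,\,20.0,\,26.1$. The asymptotic formula is therefore close to the conjectured exact limit even at small sizes, although our theorems make no claim there.

\section{Discussion}
\label{sec:disc}
We have found the asymptotic number of generic sources that lifted joint diagonalization can identify, at every fixed level. The basic level attains its dimension count, and the higher levels approach the full dimension of the matrix space.

Three questions are left open. The first is the behavior inside the window of width $o(D)$ around each threshold, including the exact sufficiency of \eqref{count}. The second is whether the nonzero values in Corollary~\ref{cor:froberg} equal Fr\"oberg's prediction exactly, and not only to leading order. The third is sensitivity to noise. Our results concern exact matrices, and finite-sample guarantees would require lower bounds on the nonzero singular values of the lifted system.

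\appendices

\section{Proof of Proposition~\ref{prop:multi}}
\label{app:multi}
All matching polynomials in this appendix are evaluated at $q_0$. Call a pair $(S,v)$ with $v\in S$ \emph{admissible} if $\mu_{S'}>0$ for all $S'\subseteq S\setminus\{v\}$. For such a pair, put $\theta(S,v)=1-\mu_S/\mu_{S\setminus\{v\}}$. By \eqref{rec},
\begin{equation}\label{theta}
\theta(S,v)=\sum_{w\in S,\ w\sim v}\frac{q_0}{\sigma_w},\qquad
\sigma_w=\frac{\mu_{S\setminus\{v\}}}{\mu_{S\setminus\{v,w\}}}=1-\theta(S\setminus\{v\},w).
\end{equation}
The pairs $(S\setminus\{v\},w)$ are admissible too. Hence $\theta\ge0$ on all admissible pairs, and $0<\sigma_w\le1$.

\emph{Claim.} Let $(S,v)$ be admissible, and let all $n_i$ exceed a constant depending only on $H,q_0,q$. Fix a subspace $\cR\subseteq\cV_v$ with $\dim\cR\le\theta(S,v)n_v$. Then, generically,
\begin{equation}\label{claim}
\cN_S\cap\Big(\cR\otimes\bigotimes_{i\in S\setminus\{v\}}\cV_i\Big)=0 .
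\end{equation}

We use induction on $|S|$. If $v$ has no neighbor in $S$, then $\cR=0$ and there is nothing to prove. Otherwise, by semicontinuity, it suffices to construct one example.

For each neighbor $w\in S$ of $v$, fix $\cL_w\subseteq\cV_w$ of dimension $\lfloor(1-\sigma_w)n_w\rfloor$. Choose the subspaces on the edges inside $S\setminus\{v\}$ generically. By the induction hypothesis, for all these $w$ simultaneously,
\begin{equation}\label{ih}
\text{no nonzero tensor in }\cN_{S\setminus\{v\}}\text{ has its leg $w$ in }\cL_w .
\end{equation}

By \eqref{theta}, we can write $\cR=\bigoplus_w\cR_w$ with $\dim\cR_w\le\lceil q_0n_v/\sigma_w\rceil$. Choose a complement of $\cR$ in $\cV_v$, and let $\pi_w$ be the resulting projection of $\cV_v$ onto $\cR_w$. Put
\[
\widetilde\cU_{vw}=(\cR_w\otimes\cL_w)\oplus(\ker\pi_w\otimes\cV_w).
\]
This space has a basis of rank-one tensors. For large dimensions, its codimension is
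\[
\dim\cR_w\,(n_w-\dim\cL_w)\le\Big(\frac{q_0n_v}{\sigma_w}+1\Big)(\sigma_wn_w+1)\le q\,n_vn_w .
\]
We may therefore take $\cU_{vw}$ to be the span of $\lfloor(1-q)n_vn_w\rfloor$ of these basis tensors.

Let $\bT$ belong to the left side of \eqref{claim}, and let $\bT_w$ be obtained by applying $\pi_w$ to its leg $v$. Then $\bT=\sum_w\bT_w$. The conditions on edges that avoid $v$ give $\bT_w\in\cR_w\otimes\cN_{S\setminus\{v\}}$. The condition on the edge $vw$ puts the leg $w$ of $\bT_w$ in $\cL_w$. By \eqref{ih}, every $\bT_w$ is zero. This proves the claim.

Suppose that $q_0\ge q_H$. We may lower $q_0$ to $q_H$. Take an inclusion-minimal set $S$ with $\mu_S\le0$, and any $v\in S$. Then $(S,v)$ is admissible and $\theta(S,v)\ge1$. The claim with $\cR=\cV_v$ gives $\cN_S=0$, and hence $\cN_H=0$.

Suppose instead that $q_0<q_H$. Then every pair is admissible and $\theta<1$. The space $\cN_S$ lies in $\cV_v\otimes\cN_{S\setminus\{v\}}$. By the claim, it meets $\cR\otimes\cN_{S\setminus\{v\}}$ only in zero when $\dim\cR=\lfloor\theta(S,v)n_v\rfloor$. Thus
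\[
\dim\cN_S\le\Big(\frac{\mu_S}{\mu_{S\setminus\{v\}}}\,n_v+1\Big)\dim\cN_{S\setminus\{v\}} .
\]
Removing the vertices one at a time and multiplying these inequalities completes the proof.

\section{Proof of Theorem~\ref{th:dim}}
\label{app:dim}
The statement is trivial if $H$ has no edge, so assume that it has one.

\emph{Upper bound.} By semicontinuity, it suffices to bound $\dim\cU^H$ for one choice of $P$ linearly independent rank-one matrices. This covers every $s$. Fix $0<q_0<q'<q$, and fix an integer $b$ so large that $(1-q')(1-1/b)>1-q$.

In case (S), split the coordinates into $b$ blocks, $\F^M=\cV_1\oplus\dots\oplus\cV_b$, whose dimensions $n_x$ differ by at most one. For $x<y$, take $\lfloor(1-q')n_xn_y\rfloor$ generic pairs $(\mathbf u,\mathbf u')\in\cV_x\times\cV_y$. Let $\cU_{xy}$ be the span of the tensors $\mathbf u\otimes\mathbf u'$, and let $\cU_{yx}$ be its transpose. The matrices $(\mathbf u+\mathbf u')(\mathbf u+\mathbf u')^\top$ are linearly independent, as their off-diagonal blocks show. For large $M$ there are at least $P$ of them. Let $\cU$ be the span of $P$ of them. For $x\ne y$, the $(x,y)$ block of every matrix in $\cU$ lies in $\cU_{xy}$.

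In case (R), split both $\F^m$ and $\F^n$ into $b$ nearly equal blocks. In each of the $b^2$ matrix blocks, let $\cU_{xy}$ be spanned by generic rank-one matrices, their number being $1-q'$ times the dimension of the block, rounded down. Again let $\cU$ be the span of $P$ of all these matrices.

Assigning a block to each leg selects a component of a tensor $\bT\in\cT_H$. Consider the assignments whose block labels are strictly increasing; in case (R), we require this on each side of $H$ separately. The corresponding components can be prescribed freely. Their total dimension is $(\beta_b+o(1))\dim\cT_H$, where
\[
\beta_b=\prod_{i<d}(1-i/b)\ \text{ in case (S)},\qquad
\beta_b=\prod_{i<d}(1-i/b)\prod_{i<d'}(1-i/b)\ \text{ in case (R)}.
\]

If $\bT\in\cU^H$, then each of these components lies in a space $\cN_H$ as in Proposition~\ref{prop:multi}, with $q'$ in place of $q$. Indeed, different edges receive different pairs of blocks, and so they receive separately chosen generic subspaces. The number of assignments is bounded, so the proposition applies to all of them together. It follows that
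\[
\limsup\frac{\dim\cU^H}{\dim\cT_H}\le1-\beta_b+\beta_b\,\mu_H^+(q_0).
\]
Letting $b\to\infty$ and then $q_0\uparrow q$ proves the upper bound.

\emph{Lower bound.} We may assume that $q<q_H$. Let $g_H(i)$ be the minimum of $\dim\cU^H$ over all subspaces of dimension $i$. It is attained by a $(0,i)$-generic subspace. Let $H^-$ be $H$ with both ends of one edge removed, and let $e(H)$ be the number of edges of $H$.

Take a generic basis of $\cE$, with dual basis $\xi_1,\dots,\xi_D$, and let $\cU_i$ be the span of its first $i$ elements. Contracting one edge with $\xi_i$ maps $\cU_i^H$ into $\cU_i^{H^-}$, and the kernel of this map is $\cU_{i-1}^H$. Therefore $g_H(i)-g_H(i-1)\le g_{H^-}(i)$. Since $g_H(D)=\dim\cT_H$, summation gives
\begin{equation}\label{lower}
\frac{g_H(P)}{\dim\cT_H}\ge1-\frac{D\dim\cT_{H^-}}{\dim\cT_H}\int_0^{1-P/D}\frac{g_{H^-}(\lceil(1-u)D\rceil)}{\dim\cT_{H^-}}\,du .
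\end{equation}

The factor in front of the integral tends to $\binom d2$ in case (S) and to $dd'$ in case (R), that is, to $e(H)$. The integrand is at most one. For $0<u<q_H$, its limit superior is at most $\mu_{H^-}(u)$, by the upper bound applied to $H^-$. Finally, counting matchings with a marked edge gives $\mu_H'=-e(H)\mu_{H^-}$. By Fatou's lemma, the limit inferior of the right side of \eqref{lower} is at least
\[
1-e(H)\int_0^q\mu_{H^-}(u)\,du=\mu_H(q).
\]

\section{Proof of Theorem~\ref{th:main}}
\label{app:main}
Write $H=H_k$, and assume without loss of generality that $\varepsilon<\min\{q_H,1-q_H\}$. Note that $\dim\cT_H$ lies between two positive constant multiples of $D^k$, and that $\cU^H$ increases with $\cU$.

For (b), apply the lower bound of Theorem~\ref{th:dim} with $q=q_H-\varepsilon$. For large sizes it gives $\dim\cU^H\ge\frac12\mu_H(q_H-\varepsilon)\dim\cT_H>D\ge s$, so \eqref{success} fails.

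For (a), we treat $s=P$ in Steps 1 and 2, and general $s$ in Step 3. Write $\bV_p=\ba_p\otimes\bb_p$, where $\bb_p=\ba_p$ in case (S). Each $\bT\in\cU^H$ has a unique expansion
\[
\bT=\sum_{p_1,\dots,p_k}c(p_1,\dots,p_k)\,\bV_{p_1}\otimes\dots\otimes\bV_{p_k},
\]
and $c$ is symmetric. We must show that $c$ vanishes unless all its arguments are equal.

\emph{Step 1: coefficients with $k$ distinct indices vanish.} Both $\cU^H$ and its subspace defined by $c(1,\dots,k)=0$ have generically constant dimension. So if the assertion is false, then, after relabeling, a generic $P$-tuple admits a tensor $\bT\in\cU^H$ with $c(1,\dots,k)\ne0$.

Let $t=\lfloor\varepsilon D/(2k)\rfloor$. Take generic rank-one matrices $\bV_{k+1},\dots,\bV_P$, together with $k$ further groups of $t$ generic rank-one matrices each. Let $\widehat\cU$ be the span of all of them. Its dimension is at most $(1-q_H-\varepsilon/2)D$. Theorem~\ref{th:dim} therefore gives $\dim\widehat\cU^H=o(D^k)$, uniformly in $P$.

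There are $t^k$ ways $I$ to choose one matrix from each group. Each choice, together with $\bV_{k+1},\dots,\bV_P$, is a generic $P$-tuple. It thus yields a tensor $\bT_I\in\widehat\cU^H$ whose coefficient at $I$ is nonzero. The coefficient of $\bT_I$ at any other choice $I'$ is zero, because $I'$ contains a matrix outside that $P$-tuple. The $t^k$ tensors $\bT_I$ are therefore linearly independent. For large sizes, this contradicts $\dim\widehat\cU^H=o(D^k)$.

\emph{Step 2: the other nondiagonal coefficients vanish.} Among the nonzero coefficients of $\bT$, choose one with the largest number $j$ of distinct indices, and suppose that $j\ge2$. By Step 1, $j<k$, so some index $p_1$ is repeated. Let $p_2$ be a different index. Write the chosen coefficient as $c(p_1,p_2,J)$, where $J$ lists the other $k-2$ indices. The set $\cJ$ of values in $J$ contains $p_1$, and $j-1\le|\cJ|\le k-2$.

Contract the last $k-2$ factors of $\bT$ with functionals dual to the $\bV_p$, as prescribed by $J$. The result lies in $\cT_{H_2}$, and so does each $\bV_p\otimes\bV_p$. Subtracting the diagonal terms gives
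\[
\bC=\sum_{p\ne p'}c(p,p',J)\,\bV_p\otimes\bV_{p'}\in\cT_{H_2}.
\]
If $p\ne p'$ both lie outside $\cJ$, then $(p,p',J)$ has at least $j+1$ distinct indices, so its coefficient is zero. Hence
\begin{equation}\label{star}
\bC=\sum_{i\in\cJ}(\bV_i\otimes\bU_i+\bU_i\otimes\bV_i),\qquad
\bU_i=\sum_{p\notin\cJ}c(i,p,J)\bV_p+\frac12\sum_{i'\in\cJ\setminus\{i\}}c(i,i',J)\bV_{i'} .
\end{equation}

Number the legs of $\bC$ so that legs 1 and 3 carry the vectors $\ba$, and legs 2 and 4 carry the vectors $\bb$. In both cases (S) and (R), $\bC$ is invariant under exchanging legs 2 and 4. Let $\alpha$ and $\beta$ be the quotient maps by $\spn\{\ba_i:i\in\cJ\}$ and $\spn\{\bb_i:i\in\cJ\}$. Applying $\alpha$ to leg 1 and $\beta$ to leg 4 annihilates every term of \eqref{star}. By the invariance, applying $\alpha$ to leg 1 and $\beta$ to leg 2 also annihilates $\bC$. This reads
\[
\sum_{i\in\cJ}(\alpha\otimes\beta)(\bU_i)\otimes\bV_i=0,
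\]
so $(\alpha\otimes\beta)(\bU_i)=0$ for every $i\in\cJ$.

The matrices $(\alpha\otimes\beta)(\bV_p)$ with $p\notin\cJ$ are generic rank-one elements of a matrix space of the same type. That space has dimension at least $\binom{M-k+1}2$ or $(m-k)(n-k)$, which exceeds $P$ for large sizes. These matrices are thus linearly independent, and $c(i,p,J)=0$ for all $i\in\cJ$ and $p\notin\cJ$. What remains is
\[
\bC=\sum_{i\ne i'\in\cJ}c(i,i',J)\,\ba_i\otimes\bb_i\otimes\ba_{i'}\otimes\bb_{i'} .
\]
The vectors $\ba_i$, $i\in\cJ$, are linearly independent, and so are the $\bb_i$. In the associated product basis, exchanging legs 2 and 4 sends every term of this sum to a basis tensor that does not occur in it. Invariance forces $\bC=0$. This contradicts $c(p_1,p_2,J)\ne0$, and proves (a) for $s=P$.

\emph{Step 3: general $s$.} Let $\Phi$ be the quotient map from $\mathrm{Sym}^k(\cE)$ to $\mathrm{Sym}^k(\cE)/\cT_H$. For linearly independent $\bV_p$, condition \eqref{success} says that the degree-$k$ monomials in $\bV_1,\dots,\bV_P$ other than $\bV_1^k,\dots,\bV_s^k$ have linearly independent images under $\Phi$. One example suffices to prove this generically.

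Take generic rank-one matrices $\bY_1,\dots,\bY_{P+1}$. By Steps 1 and 2, applied with $\varepsilon/2$, the monomials in these matrices that are not pure powers have linearly independent images. Put $\bV_p=\bY_p$ for $p\le s$, and $\bV_p=\bY_p+\tau\bY_{P+1}$ for $s<p\le P$. As $\tau\to0$, each monomial in the $\bV_p$ tends to the corresponding monomial in $\bY_1,\dots,\bY_P$. Moreover, since $\Phi(\bY_p^k)=0$,
\[
\tau^{-1}\Phi(\bV_p^k)\longrightarrow k\,\Phi(\bY_p^{k-1}\bY_{P+1}),\qquad s<p\le P .
\]
The family in question, with these pure powers rescaled, thus converges to nonzero multiples of the images of distinct monomials that are not pure powers. The limit family is linearly independent, so the family itself is linearly independent for small $\tau\ne0$. This completes the proof.

\section{Proofs of Corollaries~\ref{cor:alg} and~\ref{cor:froberg}}
\label{app:cor}
For Corollary~\ref{cor:alg}, take $k=\lceil2/\varepsilon\rceil$. Then $q_{H_k}\le1/k\le\varepsilon/2$, so level $k$ succeeds for $P\le(1-\varepsilon)D$ by Theorem~\ref{th:main}. The procedure of Section~\ref{sec:lift} then recovers the $\bV_p$ from $\cU$.

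In (a), the space $\cU$ is known by \eqref{rankcond}. In (b) and (c), write the tensor as $\sum_p\bV_p\otimes\mathbf c_p$, where $\bV_p$ occupies the first two legs. Under the stated bounds, the $\mathbf c_p$ are generically linearly independent. The slices along the first two legs therefore span $\cU$. Once the $\bV_p$ are known up to scale, the $\mathbf c_p$ solve a linear system of full column rank.

For Corollary~\ref{cor:froberg}, regard the quadrics as linear functionals on the symmetric matrices, and let $\cU$ be their common kernel. A symmetric tensor of order $d$ annihilates all multiples of the quadrics in degree $d$ exactly when all its slices lie in $\cU$. Thus $h_d=g_{K_d}(D-r)$, in the notation of Appendix~\ref{app:dim}. The first assertion now follows from Theorem~\ref{th:dim}.

For the second assertion, use the blocks and the spaces $\cU_{xy}$ of Appendix~\ref{app:dim}, with $q_0=q_{K_d}<q'<q$. This time, let $\cU$ be a subspace of dimension $D-r$ in the space of symmetric matrices whose diagonal blocks are zero and whose $(x,y)$ blocks lie in $\cU_{xy}$. Let $\bT\in\cU^{K_d}$. A component of $\bT$ with a repeated block label vanishes, because the diagonal blocks of all slices are zero. A component with distinct labels vanishes for large $M$ by Proposition~\ref{prop:multi}. Hence $\cU^{K_d}=0$, and so $h_d=0$.

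\end{document}
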